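\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clm}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{qn}[thm]{Question}
\numberwithin{equation}{section}

\let\eps=\varepsilon
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\NN{\mathbb N}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cK{{\mathcal K}}
\def\cM{{\mathcal M}}
\def\cS{{\mathcal S}}

\begin{document}

\title{Clique factors in random subgraphs of pseudorandom graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G_q$ be obtained from a graph $G$ by keeping each edge independently with probability~$q$. We show that for all $r\geq 3$ and $c>0$ there is an $\eps>0$ with the following property. If $G$ is a $(p,\beta)$-bijumbled graph on $n\in r\NN$ vertices with $p>0$, $\delta(G)\geq cpn$ and $\beta\leq \eps p^{r-1}n$, then the threshold for $G_q$ to contain a $K_r$-factor is
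\[q^*=p^{-1}n^{-2/r}(\log n)^{1/\binom r2}.\]
This is a common generalisation of the theorem of Johansson, Kahn and Vu on clique factors in random graphs and the theorem of Morris on clique factors in pseudorandom graphs.

In particular, in every $(n,d,\lambda)$-graph with $3\mid n$, $d>0$ and $\lambda\leq\eps d^2/n$, the threshold for a triangle factor is $(n\log n)^{1/3}/d$. Chen, Chen, Han and Zhao proved this for $d=\Omega(n^{5/6}\log^{1/2}n)$ and asked how small $d$ can be. Our result answers their question: no condition on $d$ is needed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

A \emph{$K_r$-factor} of a graph is a partition of its vertex set into cliques of size $r$, and a $K_3$-factor is also called a \emph{triangle factor}. There are three classical reasons for a graph on $n\in r\NN$ vertices to have a $K_r$-factor: it may be dense, random or pseudorandom. For dense graphs, Hajnal and Szemer\'edi~\cite{HS} showed that minimum degree $(1-1/r)n$ suffices. The random case is a celebrated result of Johansson, Kahn and Vu~\cite{JKV}.

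\begin{thm}[\cite{JKV}]\label{thm:JKV}
For $r\geq 3$ and $n\in r\NN$, the threshold for the binomial random graph $G(n,q)$ to contain a $K_r$-factor is $n^{-2/r}(\log n)^{1/\binom r2}$.
\end{thm}

This is also the order of magnitude of $q$ at which every vertex first lies in a copy of $K_r$.

\vspace{2mm}

Pseudorandom graphs are deterministic graphs whose edges are distributed much like those of a random graph; see the survey~\cite{KS}. An \emph{$(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices in which all adjacency eigenvalues but the largest are at most $\lambda$ in absolute value. By the Expander Mixing Lemma, such a graph is $(d/n,\lambda)$-bijumbled in the following sense.

\begin{dfn}\label{def:bijumbled}
A graph $G$ is \emph{$(p,\beta)$-bijumbled}, where $0\leq p\leq 1$, if all $A,B\subseteq V(G)$ satisfy
\[\big|e(A,B)-p|A||B|\big|\leq\beta\sqrt{|A||B|}.\]
Here $e(A,B)$ is the number of pairs $(a,b)\in A\times B$ with $ab\in E(G)$.
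\end{dfn}

Krivelevich, Sudakov and Szab\'o~\cite{KSS} conjectured that $\lambda\leq\eps d^2/n$ forces a triangle factor when $3\mid n$. Alon's triangle-free graphs~\cite{Alon} show that only the constant in this condition could be improved. After progress by Allen, B\"ottcher, H\`an, Kohayakawa and Person~\cite{ABHKP} and by Nenadov~\cite{Nen}, among others, the conjecture was proved by Morris~\cite{Morris} in a more general form.

\begin{thm}[\cite{Morris}]\label{thm:Morris}
Given $r\geq 3$ and $c>0$, the following holds for all sufficiently small $\eps>0$. If $G$ is a $(p,\beta)$-bijumbled graph on $n\in r\NN$ vertices with $p>0$, $\delta(G)\geq cpn$ and $\beta\leq\eps p^{r-1}n$, then $G$ has a $K_r$-factor.
\end{thm}

Once a condition is known to force a spanning structure, one can ask how \emph{robustly} it does so. A standard measure is the smallest $q$ for which the structure survives, with high probability\footnote{That is, with probability tending to $1$ as $n\to\infty$, uniformly over the host graphs under consideration. We abbreviate this to \emph{whp}.}, in the random subgraph $G_q$ that keeps each edge of $G$ independently with probability $q$. For dense hosts, clique factors are well understood from this point of view. Allen, B\"ottcher, Corsten, Davies, Jenssen, Morris, Roberts and Skokan~\cite{robustCH} (for $r=3$) and Pham, Sah, Sawhney and Simkin~\cite{PSSS} (for all $r$) showed that the threshold in Theorem~\ref{thm:JKV} is unchanged when $K_n$ is replaced by any graph satisfying the Hajnal--Szemer\'edi condition.

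Random subgraphs of pseudorandom hosts were studied by Frieze and Krivelevich~\cite{FK} in connection with Hamilton cycles, for which even the hitting time is now known~\cite{CCIW}. Triangle factors were taken up by Chen, Chen, Han and Zhao~\cite{CCHZ}. They proved that if $G$ is an $(n,d,\lambda)$-graph with $3\mid n$, $\lambda=o(d^2/n)$ and
\[d=\Omega\big(n^{5/6}\log^{1/2}n\big),\]
then whp $G_q$ has a triangle factor for $q\gg(n\log n)^{1/3}/d$. They also remarked that their method extends to larger cliques. The eigenvalue condition alone allows $d$ to be almost as small as $n^{2/3}$, so a polynomial range of degrees was left open. They asked~\cite[Question~7.3]{CCHZ} for the smallest $d$ for which their conclusion holds. We answer this question by removing the restriction on $d$ altogether.

\begin{thm}\label{thm:triangle}
There are $\eps,C>0$ such that the following holds for every $(n,d,\lambda)$-graph $G$ with $3\mid n$, $d>0$ and $\lambda\leq\eps d^2/n$. If $q\geq C(n\log n)^{1/3}/d$, then whp $G_q$ contains a triangle factor.
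\end{thm}

Random regular graphs have $\lambda=O(\sqrt d)$ in this range~\cite{TY}, so Theorem~\ref{thm:triangle} applies to graphs whose degree is a large constant times $n^{2/3}$. The bound on $\lambda$ is tight up to a constant factor by Alon's construction. The bound on $q$ has the right order of magnitude for \emph{every} admissible host. This is part of our main theorem, which treats all cliques and does not require regularity.

\begin{thm}\label{thm:main}
For all $r\geq3$ and $c>0$ there are $\eps,C>0$ such that the following holds. Let $G$ be a $(p,\beta)$-bijumbled graph on $n\in r\NN$ vertices with $p>0$, $\delta(G)\geq cpn$ and $\beta\leq\eps p^{r-1}n$, and put
\[q^*:=p^{-1}n^{-2/r}(\log n)^{1/\binom r2}.\]
\begin{enumerate}[label=(\roman*)]
\item\label{main:upper} If $q\geq Cq^*$, then whp $G_q$ contains a $K_r$-factor.
\item\label{main:lower} If $q=o(q^*)$, then whp some vertex of $G_q$ lies in no copy of $K_r$.
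\end{enumerate}
\end{thm}

Theorem~\ref{thm:triangle} is the case $r=3$, $c=1$ and $p=d/n$. Taking $G=K_n$ recovers Theorem~\ref{thm:JKV}, and taking $q=1$ recovers Theorem~\ref{thm:Morris} for large $n$. Neither theorem is used in the proof. We also obtain a bound on the number of factors.

\begin{cor}\label{cor:count}
For all $r\geq 3$ and $c>0$ there are $\eps,c'>0$ such that, for large $n$, every graph as in Theorem~\ref{thm:main} has at least $\big(c'p^{\binom r2}n^{r-1}\big)^{n/r}$ distinct $K_r$-factors.
\end{cor}

For triangles, this removes both the degree restriction and a logarithmic loss from the count in~\cite{CCHZ}.

Our proof uses alternating trees (which resemble the diamond trees of~\cite{Morris}), the theory of spread measures, and a coupling in the style of Riordan~\cite{Riordan}. The next section explains how these fit together and deduces Theorem~\ref{thm:main} from one lemma and two propositions.

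\section{Proof of main theorem}\label{sec:proofmain}

Throughout the paper we write
\begin{equation}\label{eq:params}
h:=\binom r2,\qquad \Delta:=p^{r-1}n,\qquad D_0:=\prod_{i=1}^{r-2}p^in,\qquad D:=D_0\Delta=p^hn^{r-1}.
\end{equation}
Up to constant factors, in a random graph of density $p$ a vertex lies in $D_0$ copies of $K_{r-1}$ and $D$ copies of $K_r$, and a copy of $K_{r-1}$ has $\Delta$ common neighbours. Note that $(q^*)^hD=\log n$.

As in~\cite{PSSS,CCHZ}, we first construct a well distributed random $K_r$-factor of the host graph and then transfer it to the random subgraph.

\begin{dfn}\label{def:spread}
A random subset $\cF$ of a finite set $\Omega$ is \emph{$\varphi$-spread} if $\PP[\cS\subseteq\cF]\leq\varphi^{|\cS|}$ for all $\cS\subseteq\Omega$.
\end{dfn}

We write $\Omega_\pi$ for the random set containing each element of $\Omega$ independently with probability $\pi$. The following is the binomial form of a theorem of Frankston, Kahn, Narayanan and Park~\cite[Theorem~1.6]{FKNP}.

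\begin{thm}\label{thm:FKNP}
There is an absolute constant $K_0$ such that the following holds. Let $\cF$ be a $\varphi$-spread random subset of $\Omega$ which always has at most $\ell$ elements, and let $K_0\varphi\log\ell\leq\pi\leq1$. Then, with probability tending to $1$ as $\ell\to\infty$, the set $\Omega_\pi$ contains some possible value of $\cF$.
\end{thm}

We will take $\Omega$ to be a set of $r$-cliques, and we need an $O(1/D)$-spread $K_r$-factor. For comparison, we recall the structure at the centre of the proof of Theorem~\ref{thm:Morris}, earlier versions of which were used by Krivelevich~\cite{Kri} and Nenadov~\cite{Nen}.

\begin{dfn}\label{def:diamond}
A \emph{$K_r$-diamond tree} consists of an auxiliary tree on a set $R$ of \emph{removable vertices}, together with an \emph{interior clique} for each edge $uv$ of this tree. The interior clique of $uv$ is a copy of $K_{r-1}$ in the common neighbourhood of $u$ and $v$. The interior cliques are disjoint from each other and from $R$.
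\end{dfn}

Whichever removable vertex is deleted, what remains of a diamond tree has a $K_r$-factor, as each interior clique can take its endpoint further from the deleted vertex. The key idea of~\cite{Morris} is to grow diamond trees until their removable sets are large enough for pseudorandomness to connect them.

We cannot do this inside $G_q$. Already for $G=K_n$ and $r=3$, at the threshold there are only $n^{2/3+o(1)}$ pairs of triangles sharing an edge. However, only the final factor has to survive in $G_q$, and not the structure that was used to find it. We therefore work in the host, and we choose in advance a random family of disjoint $(r-1)$-cliques, which we also call interior cliques.

\begin{dfn}\label{def:extension}
Let $\cM$ be a family of disjoint $(r-1)$-cliques and let $Y$ be a set of vertices disjoint from these cliques. The \emph{extension graph} $B(\cM,Y)$ is the bipartite graph with parts $\cM$ and $Y$ in which $S\in\cM$ is joined to $y\in Y$ when $S\cup\{y\}$ is an $r$-clique.
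\end{dfn}

\begin{obs}\label{obs:extension}
A perfect matching of $B(\cM,Y)$ gives a $K_r$-factor on the vertices of $\cM$ and $Y$. If a maximum matching misses $y\in Y$, then an alternating tree grown from $y$ is a $K_r$-diamond tree, with its interior cliques in $\cM$ and its removable vertices in $Y$.
\end{obs}

We will choose $\cM$ at random and keep only a bounded number of random edges at each vertex of the extension graph. A count of all possible trees will show that, even then, every alternating tree grows to linear size. Two such trees are joined by an edge, and this yields a perfect matching.

It is convenient to first discard a few edges of the host. In the next definition, $C_0=C_0(r)\geq1$ is the constant from Lemma~\ref{lem:uppercount} below.

\begin{dfn}\label{def:clean}
Given $r$, $c$, $p$ and $\xi>0$, an $n$-vertex graph $\Gamma$ is \emph{$\xi$-clean} if the following hold.
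\begin{enumerate}[label=(C\arabic*)]
\item\label{C:deg} We have $p\geq n^{-1/(2r-3)}$, and all degrees lie between $cpn/2$ and $2pn$.
\item\label{C:codeg} Every edge lies in at most $4p^{3/2}n$ triangles.
\item\label{C:low} If $|T|\geq\xi p^{r-2}n$, then at most $\xi p^{r-2}n$ vertices have fewer than $p|T|/2$ neighbours in~$T$.
\item\label{C:high} If $t\geq\max\{|T|,\xi p^{r-2}n\}$, then at most $\xi\min\{|T|,p^{r-2}n\}$ vertices have more than $2pt$ neighbours in $T$.
\item\label{C:count} For $0\leq k\leq r-1$, the neighbourhood of any vertex contains at most $C_0n^kp^{\binom{k+1}2}$ ordered $k$-cliques.
\end{enumerate}
\end{dfn}

The lower bound on $p$ in~\ref{C:deg} gives
\begin{equation}\label{eq:basic}
\Delta\geq n^{1/3}\qquad\text{and}\qquad q^*\leq n^{-1/r}\log n.
\end{equation}

\begin{lem}\label{lem:clean}
For all $r\geq3$ and $0<c,\xi\leq1$, the following holds if $\eps>0$ is small enough and $n$ is large. Every $n$-vertex $(p,\beta)$-bijumbled graph with $p>0$, minimum degree at least $cpn$ and $\beta\leq\eps p^{r-1}n$ has a $\xi$-clean spanning subgraph.
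\end{lem}

Our first proposition supplies the random factor, viewed as a subset of the set $\cK(\Gamma)$ of $r$-cliques of $\Gamma$.

\begin{prop}\label{prop:spread}
For all $r\geq3$ and $0<c\leq1$ there are $0<\xi\leq 1$ and $C_*>0$ such that, for large $n\in r\NN$, every $\xi$-clean graph on $n$ vertices has a $(C_*/D)$-spread random $K_r$-factor.
\end{prop}

Theorem~\ref{thm:FKNP} concerns cliques that are selected independently, whereas the cliques of $\Gamma_q$ are correlated. Our second proposition shows that the difference costs only a constant factor.

\begin{prop}\label{prop:coupling}
For every $r\geq3$ there is a $\kappa>0$ such that the following holds for every fixed $C>0$. Let $\Gamma$ be $\xi$-clean for some $\xi$, let $q=Cq^*$ and let $\pi=\kappa q^h$. Then $\Gamma_q$ and $\cK(\Gamma)_\pi$ can be coupled so that whp every member of $\cK(\Gamma)_\pi$ is a clique of $\Gamma_q$.
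\end{prop}

We can now prove the main theorem. For part~\ref{main:lower} we also use two simple lemmas from Section~\ref{sec:bijumbled}.

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:count}]
We may assume that $c\leq1$. Take $\xi$ and $C_*$ from Proposition~\ref{prop:spread}, $\kappa$ from Proposition~\ref{prop:coupling} and $\eps\leq1/2$ from Lemma~\ref{lem:clean}. Choose $C$ with $\kappa C^h\geq K_0C_*$. Let $\Gamma$ be a $\xi$-clean spanning subgraph of $G$.

By monotonicity it suffices to prove~\ref{main:upper} for $q=Cq^*$, which is less than $1$ by~\eqref{eq:basic}. We have
\[\pi:=\kappa q^h=\kappa C^h\frac{\log n}{D}\geq K_0\frac{C_*}{D}\log n.\]
By Proposition~\ref{prop:spread} and Theorem~\ref{thm:FKNP}, whp $\cK(\Gamma)_\pi$ contains a $K_r$-factor. By Proposition~\ref{prop:coupling}, whp $\Gamma_q$ contains one too, and hence so does $G_q$. Moreover, the random factor of Proposition~\ref{prop:spread} takes each value with probability at most $(C_*/D)^{n/r}$, which proves Corollary~\ref{cor:count}.

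For~\ref{main:lower}, Lemma~\ref{lem:degrees} shows that at most $\eps^2n$ vertices have degree greater than $2pn$ in $G$. Fix a set $S$ of $\lceil n^{1/(4r)}\rceil$ other vertices. By~\eqref{eq:basic} we have $|S|^2q=o(1)$, so whp $G_q$ has no edge inside $S$. Reveal the graph $G_q-S$, and for $v\in S$ let $Y_v$ be the number of its $(r-1)$-cliques that lie in $N^G(v)$. Lemma~\ref{lem:uppercount} gives
\[\EE\big[q^{r-1}Y_v\big]\leq C_0Dq^h=o(\log n).\]
By Markov's inequality, whp at least half of the $v\in S$ satisfy $q^{r-1}Y_v\leq(\log n)/(16r)$. By Harris's inequality, the conditional probability that such a vertex $v$ extends none of these $Y_v$ cliques in $G_q$ is at least
\[(1-q^{r-1})^{Y_v}\geq\exp(-2q^{r-1}Y_v)\geq n^{-1/(8r)}.\]
These events depend on disjoint sets of edges, so whp one of them occurs. If $G_q$ has no edge inside $S$, then the corresponding vertex lies in no copy of $K_r$.
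\end{proof}

Several of our tools have precedents. Completing a partial embedding by a bipartite matching goes back at least to Alon and F\"uredi~\cite{AF}, and random matchings were used for this purpose by R\"odl and Ruci\'nski~\cite{RR}. Pham, Sah, Sawhney and Simkin~\cite{PSSS} obtained spread matchings in dense bipartite graphs by letting each vertex choose a few random edges. Couplings like Proposition~\ref{prop:coupling} were introduced for complete hosts by Riordan~\cite{Riordan} and Heckel~\cite{Heckel}, and one for triangles in expanders appears in~\cite{CCHZ}. Our version develops the thinning that Riordan used for triangles. The main difference from~\cite{CCHZ} is the construction of the spread factor, which is carried out there by iterative absorption.

\vspace{2mm}

Section~\ref{sec:prelim} collects preliminaries and proves Lemma~\ref{lem:clean}. In Section~\ref{sec:trees} we count alternating trees in order to find spread perfect matchings in sparse bipartite graphs. We apply this to a random extension graph in Section~\ref{sec:spread}, proving Proposition~\ref{prop:spread}. Proposition~\ref{prop:coupling} is proved in Section~\ref{sec:coupling}.

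\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
For a set or tuple $S$ of vertices, $N(S)$ denotes its common neighbourhood, with $N(\emptyset)$ being the whole vertex set. We put $N_T(S):=N(S)\cap T$ and $\deg_T(S):=|N_T(S)|$, and we add a superscript when the graph is not clear from the context. We call the vertices of $N(S)$ the \emph{neighbours} of $S$ and say that they are \emph{adjacent} to $S$. An \emph{ordered $k$-clique} is a $k$-tuple of pairwise adjacent vertices. Logarithms are natural, $n$ is always sufficiently large, and we omit floors and ceilings where they do not matter.

\subsection{Properties of bijumbled graphs}\label{sec:bijumbled}
In this subsection $G$ is an $n$-vertex $(p,\beta)$-bijumbled graph with $p>0$ and $\beta\leq\eps p^{r-1}n$, where $\eps\leq1$. We start with two standard facts; compare~\cite[Section~3.2]{Morris}.

\begin{fact}\label{fact:dense}
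If $\delta(G)\geq cpn$ and $\eps^2\leq c/4$, then $p\geq n^{-1/(2r-3)}$.
\end{fact}

\begin{proof}
As $n$ is large, we may assume that $p\leq1/2$. If $v$ has degree $d$, then Definition~\ref{def:bijumbled} applied to $\{v\}$ and $N(v)$ gives $d\leq pd+\beta\sqrt d$. Hence $\eps^2p^{2r-2}n^2\geq\beta^2\geq d/4\geq cpn/4$, and so $p^{2r-3}n\geq1$.
\end{proof}

\begin{lem}\label{lem:degrees}
Let $T\subseteq V(G)$ and $x>0$. At most $\beta^2|T|/x^2$ vertices $v$ satisfy $\deg_T(v)\geq p|T|+x$, and the same bound holds for the vertices with $\deg_T(v)\leq p|T|-x$.
\end{lem}

\begin{proof}
If $B$ is either of these sets of vertices, then $x|B|\leq\big|e(B,T)-p|B||T|\big|\leq\beta\sqrt{|B||T|}$.
\end{proof}

Next we bound the number of cliques in a set that is about as large as a neighbourhood.

\begin{lem}\label{lem:uppercount}
There is a constant $C_0=C_0(r)\geq1$ such that, for $0\leq k\leq r-1$, every set of at most $2pn$ vertices of $G$ contains at most $C_0n^kp^{\binom{k+1}2}$ ordered $k$-cliques.
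\end{lem}

\begin{proof}
The case $k=0$ is trivial. For $1\leq k\leq r-1$ we prove by induction that there is a constant $A_k$ with the following property: if $t\geq p^{r-k}n$ and $|T|\leq t$, then $T$ contains at most $A_kt^kp^{\binom k2}$ ordered $k$-cliques. The lemma then follows by taking $t=2pn$.

We can take $A_1=1$. For $k=2$ we have $\beta\leq pt$, so $e(T,T)\leq pt^2+\beta t\leq2pt^2$. Let $k\geq3$, and count cliques according to their first vertex $v$. If $\deg_T(v)\leq2pt$, then by induction $v$ is the first vertex of at most $A_{k-1}(2pt)^{k-1}p^{\binom{k-1}2}$ of them. By Lemma~\ref{lem:degrees}, the number of other vertices $v$ is at most
\[\frac{\beta^2}{p^2t}\leq\frac{p^{2r-4}n^2}{t}\leq p^{2k-4}t\leq p^{k-1}t.\]
By induction again, each of these is the first vertex of at most $A_{k-1}t^{k-1}p^{\binom{k-1}2}$ cliques. So we can take $A_k=(2^{k-1}+1)A_{k-1}$.
\end{proof}

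\begin{proof}[Proof of Lemma~\ref{lem:clean}]
Let $\eps$ be small in terms of $c$ and $\xi$. The bound on $p$ is Fact~\ref{fact:dense}. Put $y:=\eps^2p^{2r-4}n$, and note that $y\leq\eps^2p^{r-1}n$ because $r\geq3$.

By Lemma~\ref{lem:degrees}, the set $V_+$ of vertices of degree greater than $2pn$ has size at most $y$. At each $v\in V_+$, keep $\lceil pn\rceil$ edges going to vertices outside $V_+$ and delete all other edges. The resulting graph $G'$ has maximum degree at most $2pn$. Let $\Gamma$ be obtained from $G'$ by deleting every edge that lies in more than $4p^{3/2}n$ triangles of $G'$. Then~\ref{C:codeg} holds, and~\ref{C:count} follows from Lemma~\ref{lem:uppercount}.

Suppose that $uv$ is deleted in the second step, and let $T=N^{G'}(v)$. Then $\deg^G_T(u)\geq p|T|+2p^{3/2}n$. By Lemma~\ref{lem:degrees}, for each $v$ there are at most $2pn\beta^2/(4p^3n^2)\leq y$ such vertices $u$. Thus a vertex outside $V_+$ loses at most $2y$ edges in total, and a vertex of $V_+$ keeps at least $pn-y$ edges. This gives~\ref{C:deg}.

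Let $|T|\geq\xi p^{r-2}n$, so that $2y\leq p|T|/4$. A vertex with $\deg^\Gamma_T(v)<p|T|/2$ either lies in $V_+$ or has $\deg^G_T(v)<3p|T|/4$. The number of such vertices is at most
\[y+\frac{16\beta^2}{p^2|T|}\leq y+\frac{16\eps^2}{\xi}p^{r-2}n\leq\xi p^{r-2}n,\]
which proves~\ref{C:low}. Finally, in the setting of~\ref{C:high}, the number of vertices with more than $2pt$ neighbours in $T$ is at most $\beta^2|T|/(pt)^2$. This is at most $\eps^2\xi^{-2}|T|$, and it is also at most $\eps^2\xi^{-1}p^{r-2}n$.
\end{proof}

\subsection{Probabilistic tools}
We use the following standard inequalities; see~\cite[Chapter~2]{JLR}. Let $X$ be binomial or hypergeometric. Chernoff's bounds state that
\[\PP[X\leq x/2]\leq e^{-x/8}\ \text{ if }\EE X\geq x,\qquad\text{and}\qquad\PP[X\geq2x]\leq e^{-x/3}\ \text{ if }\EE X\leq x.\]
For binomial $X$ and $s\in\NN$ we also have $\PP[X\geq s]\leq(\EE X)^s$. Harris's inequality states that $\EE[fg]\geq\EE[f]\,\EE[g]$ whenever $f$ and $g$ are decreasing functions of $\Omega_q$.

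\section{Diamond trees and spread matchings}\label{sec:trees}

In this section we show that mild expansion suffices for a bipartite graph to have a well spread perfect matching. In the application, the alternating trees rooted on one side are the diamond trees of Observation~\ref{obs:extension}. The point of the proof is that a union bound over trees costs only a constant factor per vertex, while a union bound over vertex sets would cost a polynomial factor.

\begin{lem}\label{lem:matching}
For all $K\geq1$ and $\alpha,\zeta>0$ there is a constant $C_2$ such that the following holds for large $m$ and all $d\geq m^{1/4}$. Let $B$ be a bipartite graph with parts $X_1$ and $X_2$ of size $m$ such that
\begin{enumerate}[label=(B\arabic*)]
\item\label{B:deg} all degrees lie between $d$ and $Kd$;
\item\label{B:small} $e(S,T)\leq dt/4$ whenever $S\subseteq X_1$, $T\subseteq X_2$ and $|S|,|T|\leq t\leq\alpha m$;
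\item\label{B:large} $e(S,T)\geq\zeta dm$ whenever $S\subseteq X_1$, $T\subseteq X_2$ and $|S|,|T|\geq\alpha m$.
\end{enumerate}
Then $B$ has a $(C_2/d)$-spread random perfect matching.
\end{lem}

\begin{proof}
Fix an integer $k\geq36$ with $e^{-k\zeta/K}\leq1/8$ and $(8Kk)^22^{-(k/2-2)}\leq1/2$. Let every vertex make $k$ independent \emph{picks}, each a uniformly random edge at that vertex, and let $B'$ be the graph of picked edges. An edge can be produced by $2k$ different picks, each with probability at most $1/d$, and distinct edges need distinct picks. Hence $E(B')$ is $(2k/d)$-spread. We will show that $B'$ has a perfect matching with probability at least $1/2$. Conditioning on this event and taking any perfect matching of $B'$ then proves the lemma with $C_2=4k$.

Suppose that a maximum matching of $B'$ misses $x_1\in X_1$ and $x_2\in X_2$. Let $S_i\subseteq X_i$ consist of $x_i$ and all vertices of $X_i$ that can be reached from $x_i$ by an alternating path in $B'$. Let $T_i$ be the set of vertices with a $B'$-neighbour in $S_i$. As there is no augmenting path, the matching pairs $T_i$ with $S_i\setminus\{x_i\}$. So $|T_i|=|S_i|-1$, and $S_i\cup T_i$ is spanned by an alternating tree in $B'$.

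We claim that $B'$ has no edge between $S_1$ and $S_2$. Otherwise some alternating path from $x_2$ meets $T_1$. Let $z$ be its first vertex in $T_1$. As $z$ is matched, we have $z\neq x_2$, and so $z$ is preceded on the path by its partner, which lies in $S_1$. The vertex before that then lies in $T_1$, a contradiction.

It follows that one of two events occurs.
\begin{enumerate}[label=(\alph*)]
\item\label{ev:large} Some $S_1\subseteq X_1$ and $S_2\subseteq X_2$ of size at least $\alpha m$ have no edge of $B'$ between them.
\item\label{ev:small} For some $2\leq t\leq\alpha m$, the graph $B'$ contains a tree with vertex classes $S$ and $T$, where $|S|=t$ and $|T|=t-1$, such that every pick made by a vertex of $S$ ends in $T$.
\end{enumerate}
By~\ref{B:deg} and~\ref{B:large}, the picks made by a fixed set $S_1$ as in~\ref{ev:large} all miss $S_2$ with probability at most $\exp(-k\,e(S_1,S_2)/(Kd))\leq8^{-m}$. There are at most $4^m$ choices for the two sets, so~\ref{ev:large} has probability $o(1)$.

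Now consider~\ref{ev:small}. There are at most $4^{2t-2}$ rooted plane trees with $2t-2$ edges, so $B$ has at most $2m(4Kd)^{2t-2}$ subtrees of this size. Fix one, with classes $S$ and $T$. There are at most $(2k)^{2t-2}$ ways to name, for each of its edges, a pick that is to produce it. The named picks do so with probability at most $d^{-(2t-2)}$. By~\ref{B:small}, at least $t/2$ vertices of $S$ have at most $d/2$ neighbours in $T$ in the graph $B$. These vertices make at least $(k/2-2)t$ picks that were not named, and each such pick ends in $T$ with probability at most $\min\{1/2,t/d\}$. So the probability of~\ref{ev:small} is at most
\[\sum_{t\geq2}2m\Big((8Kk)^2\min\{1/2,t/d\}^{k/2-2}\Big)^t.\]
For $t\leq\sqrt d$ we have $t/d\leq m^{-1/8}$, so the expression in brackets is $O(m^{-2})$. For $t>\sqrt d$ it is at most $1/2$. Hence the sum is $o(1)$.
\end{proof}

\section{A spread clique factor}\label{sec:spread}

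In this section we prove Proposition~\ref{prop:spread}. Throughout, $\Gamma$ is a $\xi$-clean graph with vertex set $V$, all cliques and neighbourhoods are taken in $\Gamma$, and
\[a:=\frac{n}{10r}.\]

\subsection{Candidates for the interior cliques}
We only use interior cliques whose common neighbourhoods are not too large.

\begin{dfn}\label{def:tame}
An ordered clique $(v_1,\ldots,v_{r-1})$ is \emph{tame} if $|N(v_1,\ldots,v_j)|\leq(2p)^jn$ for all $j\in[r-1]$.
\end{dfn}

Our first lemma ensures that each random choice below is made from many options.

\begin{lem}\label{lem:many}
For every $\sigma>0$ there are $c_1=c_1(r)>0$ and $c_2=c_2(r,\sigma)>0$ such that the following hold if $\xi$ is small enough.
\begin{enumerate}[label=(\roman*)]
\item\label{many:tame} If $|W|,|U|\geq a$, then $W$ contains at least $c_1nD_0$ tame cliques $S$ with $\deg_U(S)\geq(p/2)^{r-1}|U|$.
\item\label{many:link} If $|W|\geq\sigma pn$, then $W$ contains at least $c_2D$ copies of $K_{r-1}$.
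\end{enumerate}
\end{lem}

\begin{proof}
In both parts we choose $v_1,\ldots,v_{r-1}$ in turn and write $W_j:=N_W(v_1,\ldots,v_j)$.

For~\ref{many:tame}, we maintain that $|W_j|\geq(p/2)^j|W|$, that $\deg_U(v_1,\ldots,v_j)\geq(p/2)^j|U|$ and that $|N(v_1,\ldots,v_j)|\leq(2p)^jn$. For $0\leq j\leq r-2$, all three of these bounds are at least $6\xi p^{r-2}n$. By~\ref{C:low} and~\ref{C:high}, at most $3\xi p^{r-2}n\leq|W_j|/2$ vertices of $W_j$ are unsuitable as $v_{j+1}$. So we obtain at least $\prod_{j=0}^{r-2}\frac12(p/2)^ja$ cliques, which is a constant multiple of $nD_0$.

For~\ref{many:link}, we maintain that $|W_j|\geq(p/2)^j|W|$ for $j\leq r-2$. For $j\leq r-3$ this gives $|W_j|\geq2\xi p^{r-2}n$, so by~\ref{C:low} at least half of $W_j$ is suitable as $v_{j+1}$. Any vertex of $W_{r-2}$ can serve as $v_{r-1}$. We obtain at least $\prod_{j=0}^{r-2}\frac12(p/2)^j\sigma pn$ ordered cliques, which is a constant multiple of $D$.
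\end{proof}

The next lemma shows that few tame cliques have an atypical number of neighbours in any given set. It is essential that the bound in the second part is proportional to $|T|$.

\begin{lem}\label{lem:few}
For all $\alpha,\eta,\gamma>0$, the following hold if $\xi$ is small enough.
\begin{enumerate}[label=(\roman*)]
\item\label{few:low} If $|T|\geq\eta n$, then at most $\gamma nD_0$ tame cliques $S$ have $\deg_T(S)<(p/2)^{r-1}|T|$.
\item\label{few:high} If $|T|\leq\alpha n$, then at most $\gamma|T|D_0$ tame cliques $S$ have $\deg_T(S)>2^{r-1}\alpha\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
For a tame clique $S=(v_1,\ldots,v_{r-1})$, write $T_j:=N_T(v_1,\ldots,v_j)$. By tameness, there are at most $(2p)^in$ choices for $v_{i+1}$ once $v_1,\ldots,v_i$ are known.

For~\ref{few:low}, let $j\geq1$ be minimal with $|T_j|<(p/2)^j|T|$. Then $|T_{j-1}|\geq\xi p^{r-2}n$, and $v_j$ has fewer than $p|T_{j-1}|/2$ neighbours in $T_{j-1}$. By~\ref{C:low}, given the earlier vertices there are at most $\xi p^{r-2}n\leq\xi p^{j-1}n$ choices for $v_j$. Summing over $j$ gives at most $r2^{r^2}\xi nD_0$ cliques.

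For~\ref{few:high}, let $j\geq1$ be minimal with $|T_j|>(2p)^j\alpha n$. By~\ref{C:high} with $t=(2p)^{j-1}\alpha n$, given the earlier vertices there are at most $\xi|T_{j-1}|$ choices for $v_j$. The sum of $|T_{j-1}|$ over all ordered $(j-1)$-cliques counts pairs consisting of a vertex of $T$ and an ordered $(j-1)$-clique in its neighbourhood. By~\ref{C:count}, this sum is at most $C_0|T|\prod_{i=1}^{j-1}p^in$. There are at most $\prod_{i=j}^{r-2}(2p)^in$ choices for the vertices after $v_j$. Summing over $j$ gives at most $r2^{r^2}C_0\xi|T|D_0$ cliques.
\end{proof}

\subsection{The random process}
Let $\sigma:=c/(40r)$ and take $c_1$ and $c_2$ from Lemma~\ref{lem:many}. We fix the constants
\begin{equation}\label{eq:constants}
\mu:=\frac{2^{-r}}{10r},\quad C_1:=\max\Big\{2^r,\frac{6C_0}{c_1}\Big\},\quad\theta:=\frac\mu8,\quad\tau:=\frac{\mu}{8C_1},\quad\alpha:=\frac{\theta}{2^{r+1}},\quad\eta:=\frac{\alpha}{4r}.
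\end{equation}
Note that $(p/2)^{r-1}a=2\mu\Delta$ and $r\eta n\leq a$. Choose $\gamma>0$ such that
\begin{equation}\label{eq:gamma}
\Big(\frac{3\gamma}{c_1\eta}\Big)^\eta\leq\frac14\qquad\text{and}\qquad\frac{3\gamma}{c_1\tau}\leq\frac14.
\end{equation}
Finally, choose $\xi<\sigma/(2r)$ small enough for Lemmas~\ref{lem:many} and~\ref{lem:few}.

By~\ref{C:deg} and Chernoff's bound applied to a random set, there is a set $Z$ of $2a$ vertices in which every vertex of $\Gamma$ has at least $cpa/2=2\sigma pn$ neighbours. Fix such a set $Z$, and fix any set $U\subseteq V\setminus Z$ of size $2a$.

One difficulty remains to be explained. Nothing in our hypotheses prevents a vertex from having only atypical cliques in its neighbourhood, and such a vertex cannot serve as a removable vertex. We therefore use a first sample of interior cliques to detect these vertices, and we cover them separately with the help of $Z$. The process has four stages.

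\vspace{2mm}
\noindent\textbf{Stage 1: a first sample.} Draw $2a$ disjoint tame cliques in $V\setminus(U\cup Z)$, one at a time. Each is chosen uniformly from the tame cliques in this set that avoid the earlier ones. Let $\cM$ be the family obtained. At least $n/2$ vertices are available at all times, so by Lemma~\ref{lem:many}~\ref{many:tame} each draw has at least $c_1nD_0$ options.

\vspace{2mm}
\noindent\textbf{Stage 2: pruning.} Start with $X=\emptyset$ and apply the following rules, in some fixed order, for as long as possible.
\begin{itemize}
\item If some $S\in\cM$ has fewer than $\mu\Delta$ neighbours in $U\setminus X$, then discard $S$ from $\cM$.
\item If some $v\in V\setminus X$ is adjacent to fewer than $\mu\Delta$ members of $\cM$, then add $v$ to $X$.
\end{itemize}
If $|X|$ or the number of discarded cliques reaches $\eta n$, then the whole process stops and \emph{fails}. Otherwise put $U^*:=U\setminus X$, so that $|U^*|\geq a$. The vertices of discarded cliques count as unused.

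\vspace{2mm}
\noindent\textbf{Stage 3: covering $X$.} We build a family $\cF_1$ of disjoint $r$-cliques. A vertex is \emph{free} if it lies in no member of $\cM$ or $\cF_1$, and $Z'$ denotes the current set of free vertices of $Z$. While $X$ contains a free vertex, let $x$ be a free vertex of $X$ with the fewest neighbours in $Z'$. Choose a uniformly random $(r-1)$-clique in $N_{Z'}(x)$, extend it by $x$, and add the result to $\cF_1$. Treating the most endangered vertex first is a standard device; compare the covering lemma of~\cite{ABHKP}.

\begin{clm}\label{clm:cover}
At each step of Stage 3 we have $\deg_{Z'}(x)\geq\sigma pn$, and so the draw has at least $c_2D$ options.
\end{clm}

\begin{proof}
There are at most $\eta n$ steps, so $|Z'|\geq2a-r\eta n\geq a$ throughout. Consider the first step at which the treated vertex $x$ has fewer than $\sigma pn$ neighbours in $Z'$. Initially it had at least $2\sigma pn$, and each step removes at most $r$ vertices from $Z'$. So at least $s:=\lfloor\sigma pn/r\rfloor$ steps have been made, and at the start of each of the last $s$ of them, $x$ was free and had fewer than $2\sigma pn$ neighbours in $Z'$. By our rule, the vertices treated in those steps also had fewer than $2\sigma pn$ neighbours in $Z'$ at the time. Thus $s$ distinct vertices have fewer than $2\sigma pn\leq p|Z'|/2$ neighbours in the current set $Z'$. By~\ref{C:low} we get $s\leq\xi pn$, contradicting $\xi<\sigma/(2r)$. The number of options now follows from Lemma~\ref{lem:many}~\ref{many:link}.
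\end{proof}

\noindent\textbf{Stage 4: the remaining interior cliques.} Put $m:=n/r-|\cF_1|$, so that $9a\leq m\leq n/r$. Add cliques to $\cM$ one at a time until $|\cM|=m$. Each is chosen uniformly from the tame cliques that consist of free vertices outside $U^*$ and have at least $\mu\Delta$ neighbours in $U^*$. There are always at least $rm-(r-1)m-2a\geq a$ free vertices outside $U^*$. So by Lemma~\ref{lem:many}~\ref{many:tame}, each draw has at least $c_1nD_0$ options.

\vspace{2mm}

Let $Y$ be the set of free vertices at the end, and let $B:=B(\cM,Y)$. We have $|Y|=|\cM|=m$ and $U^*\subseteq Y\subseteq V\setminus X$. By the rules of Stages 2 and 4,
\begin{equation}\label{eq:mindeg}
\text{every vertex of $B$ has degree at least $\mu\Delta$.}
\end{equation}

Let $\cA$ be the set of all tame cliques drawn in Stages 1 and 4, including those that were discarded. If the process fails, then $\cA$ consists of the cliques drawn in Stage 1 and $\cF_1$ is empty.

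\begin{clm}\label{clm:spread}
For any distinct tame cliques $S_1,\ldots,S_u$ and distinct $r$-cliques $Q_1,\ldots,Q_v$, we have
\[\PP\big[S_1,\ldots,S_u\in\cA\text{ and }Q_1,\ldots,Q_v\in\cF_1\big]\leq(c_1D_0)^{-u}(c_2D)^{-v}.\]
\end{clm}

\begin{proof}
Stages 1 and 4 make at most $n$ draws in total, so there are at most $n^u$ ways to specify the draws that produce $S_1,\ldots,S_u$. Whatever has happened before, a specified draw gives the required clique with probability at most $1/(c_1nD_0)$. The clique $Q_i$ can only be produced at the first step of Stage 3 whose treated vertex lies in $Q_i$, because that vertex is no longer free afterwards. Given the past, this step produces $Q_i$ with probability at most $1/(c_2D)$. Distinct cliques need distinct steps, so the claim follows by multiplying these conditional probabilities.
\end{proof}

\subsection{Expansion of the extension graph}
Let $\cB$ be any fixed family of tame cliques. A union bound over the $\lceil s\rceil$-element subsets of $\cB$, using Claim~\ref{clm:spread}, gives
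\begin{equation}\label{eq:tail}
\PP\big[|\cA\cap\cB|\geq s\big]\leq\Big(\frac{3|\cB|}{c_1D_0s}\Big)^s\qquad\text{for all }s>0\text{ with }s\geq\frac{3|\cB|}{c_1D_0}.
\end{equation}
This is all that we need to know about the distribution of $\cA$.

\begin{clm}\label{clm:typical}
Whp the following hold.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A:deg} Every vertex is adjacent to at most $C_1\Delta$ members of $\cA$.
\item\label{A:large} For every $T\subseteq V$ with $|T|\geq\eta n$, fewer than $\eta n$ cliques $S\in\cA$ have $\deg_T(S)<(p/2)^{r-1}|T|$.
\item\label{A:small} For every $T\subseteq V$ with $|T|\leq\alpha n$, at most $\tau|T|$ cliques $S\in\cA$ have $\deg_T(S)>\theta\Delta$.
\end{enumerate}
\end{clm}

\begin{proof}
By~\ref{C:count}, a vertex is adjacent to at most $C_0D=C_0D_0\Delta$ tame cliques. So~\eqref{eq:tail} shows that~\ref{A:deg} fails with probability at most $n2^{-\Delta}=o(1)$. By Lemma~\ref{lem:few}~\ref{few:low}, \eqref{eq:tail} and~\eqref{eq:gamma}, a given set $T$ violates~\ref{A:large} with probability at most $4^{-n}$, and there are at most $2^n$ such sets.

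For~\ref{A:small} there are too many sets for a direct union bound. We replace each set by a small sample of it, in the spirit of Sapozhenko's approximations~\cite{Sap}. Put $\rho:=\Delta^{-1/2}$, and for $T'\subseteq V$ let
\[\cB(T'):=\{S\text{ tame}:\deg_{T'}(S)>\rho\theta\Delta/2\}.\]
Consider a set $T$ of size $t$. We may assume that $\theta\Delta<t\leq\alpha n$, since~\ref{A:small} is trivial for smaller sets. We claim that there is a set $T'\subseteq T$ with $|T'|\leq2\rho t$ and
\begin{equation}\label{eq:sandwich}
\{S\text{ tame}:\deg_T(S)>\theta\Delta\}\subseteq\cB(T')\subseteq\{S\text{ tame}:\deg_T(S)>\theta\Delta/4\}.
\end{equation}
Indeed, let $T'$ contain each vertex of $T$ independently with probability $\rho$. The bound on $|T'|$ holds with probability at least $1/2$. By Chernoff's bounds and~\eqref{eq:basic}, the probability that~\eqref{eq:sandwich} fails is at most $n^{r-1}\exp(-\theta\sqrt\Delta/12)=o(1)$. So a suitable $T'$ exists. As $\theta/4=2^{r-1}\alpha$, Lemma~\ref{lem:few}~\ref{few:high} and~\eqref{eq:sandwich} give $|\cB(T')|\leq\gamma tD_0$.

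Thus, if~\ref{A:small} fails, then there are an integer $t>\theta\Delta$ and a set $T'$ with
\[|T'|\leq2\rho t,\qquad|\cB(T')|\leq\gamma tD_0\qquad\text{and}\qquad|\cA\cap\cB(T')|\geq\tau t.\]
For a given $t$, the number of sets satisfying the first condition is at most $(n+1)^{2\rho t}\leq2^{\tau t}$, because $\rho\log n\to0$. A fixed set satisfying the second condition satisfies the third with probability at most $4^{-\tau t}$, by~\eqref{eq:tail} and~\eqref{eq:gamma}. Hence~\ref{A:small} fails with probability at most $\sum_{t>\theta\Delta}2^{-\tau t}=o(1)$.
\end{proof}

\begin{clm}\label{clm:success}
If \ref{A:deg}--\ref{A:small} hold, then the process does not fail, and $B$ satisfies \ref{B:deg}--\ref{B:large} with $d:=\mu\Delta$, $K:=C_1/\mu$, $\zeta:=\eta^22^{-r}$ and $\alpha$ as in~\eqref{eq:constants}.
\end{clm}

\begin{proof}
Suppose that the process fails, and consider the sets $X$ and $\cM$ at that moment. Assume first that $|X|$ has reached $\eta n$. By~\ref{A:large}, at least $2a-2\eta n\geq a$ members of $\cM$ have at least $(p/2)^{r-1}|X|$ neighbours in $X$. This gives at least $2\mu\Delta|X|$ adjacent pairs. But every vertex of $X$ is adjacent to fewer than $\mu\Delta$ members of $\cM$, a contradiction. Assume instead that $\eta n$ cliques have been discarded. Each of them has fewer than $\mu\Delta$ neighbours in $U\setminus X$, and $|U\setminus X|\geq a$. This contradicts~\ref{A:large} for $T=U\setminus X$.

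A tame clique has at most $2^{r-1}\Delta\leq C_1\Delta$ neighbours. Together with~\eqref{eq:mindeg} and~\ref{A:deg}, this gives~\ref{B:deg}. Now let $\cS\subseteq\cM$ and $T\subseteq Y$. If $|\cS|,|T|\leq t\leq\alpha m$, then~\ref{A:small} gives
\[e_B(\cS,T)\leq t\cdot\theta\Delta+\tau t\cdot C_1\Delta=dt/4,\]
which is~\ref{B:small}. If $|\cS|,|T|\geq\alpha m$, then both sets have size at least $9\alpha a\geq2\eta n$. So~\ref{A:large} gives
\[e_B(\cS,T)\geq\eta n\cdot(p/2)^{r-1}\eta n\geq\zeta dm,\]
which is~\ref{B:large}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spread}]
Run the process, and let $\cE$ be the event that \ref{A:deg}--\ref{A:small} hold. By Claim~\ref{clm:typical} we have $\PP[\cE]\geq1/2$. By~\eqref{eq:basic} we have $d\geq m^{1/4}$. So on $\cE$, Claim~\ref{clm:success} and Lemma~\ref{lem:matching} allow us to draw a perfect matching of $B$ which is $(C_2/d)$-spread, conditionally on the outcome of the process. By Observation~\ref{obs:extension}, this matching and $\cF_1$ together give a $K_r$-factor $\cF$ of $\Gamma$.

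Fix $t\geq1$ disjoint $r$-cliques. If they all belong to $\cF$, then each of them either lies in $\cF_1$, or can be written in one of at most $r!$ ways as a tame clique $S\in\cA$ together with the vertex matched to $S$. Summing over these possibilities and using Claim~\ref{clm:spread}, we see that the probability that $\cE$ occurs and all $t$ cliques belong to $\cF$ is at most
\[\Big(\frac1{c_2D}+\frac{r!}{c_1D_0}\cdot\frac{C_2}{\mu\Delta}\Big)^t=\Big(\frac{C_*}{2D}\Big)^t,\qquad\text{where }C_*:=\frac2{c_2}+\frac{2\,r!\,C_2}{c_1\mu}.\]
Hence $\cF$, conditioned on $\cE$, is $(C_*/D)$-spread.
\end{proof}

\section{From random cliques to random edges}\label{sec:coupling}

It remains to prove Proposition~\ref{prop:coupling}. Following Riordan~\cite{Riordan}, we test the cliques one at a time. The danger is that a negative answer for one clique may later rule out another. To avoid this, we report a clique that is present with probability at most $1/2$, and we condition only on the reports.

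\subsection{A general coupling}
Let $E_1,\ldots,E_N$ be $h$-element subsets of a finite set $\Omega$, and let $0<q<1$. For $I\subseteq[N]$ and $j\in[N]$, put
\[R_I:=\bigcup_{i\in I}E_i\qquad\text{and}\qquad w_j(I):=\sum_{i\neq j:\ E_i\cap E_j\neq\emptyset}q^{|E_i\setminus(E_j\cup R_I)|}.\]
Note that $w_j(I)$ does not decrease when elements are added to $I$.

\begin{lem}\label{lem:coupling}
Let $L>0$ and $\pi:=2^{-L-1}q^h$. Then $\Omega_q$ and $I=[N]_\pi$ can be coupled so that $R_I\subseteq\Omega_q$ whenever $\max_jw_j(I)\leq L$.
\end{lem}

\begin{proof}
Let $\omega=\Omega_q$, and let $u_1,\ldots,u_N$ be uniform on $[0,1]$, with all of these independent. We decide in turn for $j=1,\ldots,N$ whether $j\in I$. The \emph{history} at step $j$ is the set $J:=I\cap[j-1]$. If $w_j(J)>L$, then we \emph{give up}, and from then on we put $i\in I$ exactly when $u_i\leq\pi$. If we have not given up, let
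\[\pi_j:=\PP[E_j\subseteq\omega\mid\text{history}].\]
We will show by induction that $\pi_j\geq2\pi$. We then set $b_j:=\pi/\pi_j\leq1/2$, and put $j\in I$ exactly when $E_j\subseteq\omega$ and $u_j\leq b_j$.

In all cases $j\in I$ with probability $\pi$ given the history, so $I$ has the required distribution. If $\max_jw_j(I)\leq L$, then by monotonicity we never gave up, and so $R_I\subseteq\omega$.

To bound $\pi_j$, fix a history $J$ for which we have not given up, and write $R=R_J$. The history determines $b_1,\ldots,b_{j-1}$. Given $\omega$, the probability of this history is a constant multiple of $\mathbf 1[R\subseteq\omega]\,g(\omega)$, where
\[g(\omega):=\prod_{i\in[j-1]\setminus J}\big(1-b_i\mathbf 1[E_i\subseteq\omega]\big)\]
is positive and decreasing. Therefore
\[\pi_j=\frac{\EE\big[\mathbf 1[R\cup E_j\subseteq\omega]\,g(\omega)\big]}{\EE\big[\mathbf 1[R\subseteq\omega]\,g(\omega)\big]}=q^{|E_j\setminus R|}\,\frac{\EE[g(\omega\cup R\cup E_j)]}{\EE[g(\omega\cup R)]}.\]
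Let $\chi(\omega)$ be the number of $i\neq j$ with $E_i\cap E_j\neq\emptyset$ and $E_i\subseteq\omega\cup R\cup E_j$. Then $\chi$ is increasing and $\EE\chi=w_j(J)\leq L$. As each $b_i$ is at most $1/2$, we have $g(\omega\cup R\cup E_j)\geq g(\omega\cup R)2^{-\chi(\omega)}$. Harris's inequality and then Jensen's inequality give
\[\pi_j\geq q^h\,\EE[2^{-\chi}]\geq q^h2^{-L}=2\pi.\qedhere\]
\end{proof}

\subsection{Cliques in a clean graph}

\begin{proof}[Proof of Proposition~\ref{prop:coupling}]
Let $Q_1,\ldots,Q_N$ be the $r$-cliques of $\Gamma$, let $E_i$ be the edge set of $Q_i$ and let $\Omega=E(\Gamma)$. Put
\[L:=2^{r+22rh}+1\qquad\text{and}\qquad\kappa:=2^{-L-1}.\]
By Lemma~\ref{lem:coupling}, it suffices to show that whp $\max_jw_j(I)\leq L$, where $I=[N]_\pi$. We call $Q_i$ \emph{selected} if $i\in I$, and we view $R:=R_I$ as a graph. Note that $\pi\leq q^h=C^h(\log n)/D$.

We first show that whp
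\begin{enumerate}[label=(R\arabic*)]
\item\label{R:deg} $R$ has maximum degree at most $\log^2n$;
\item\label{R:codeg} any two vertices have at most $22r$ common neighbours in $R$.
\end{enumerate}
By~\ref{C:count}, the number of selected cliques containing a given vertex is binomial with mean $O(\log n)$. So Chernoff's bound shows that~\ref{R:deg} fails at a given vertex with probability $O(n^{-3})$. By~\ref{C:count} again, two given vertices lie together in at most $C_0D_0$ cliques. By~\eqref{eq:basic}, the expected number of these that are selected is $O((\log n)/\Delta)$, which is at most $n^{-0.3}$.

Now fix distinct vertices $u$ and $v$, and reveal which cliques containing $u$ are selected. With probability $1-O(n^{-3})$, at most $10$ of them contain $v$ and $|N^R(u)|\leq\log^2n$. Given this, consider the cliques that contain $v$ and a vertex of $N^R(u)\setminus\{v\}$, but do not contain $u$. The expected number of these that are selected is at most $n^{-0.3}\log^2n\leq n^{-1/4}$. So with probability $1-O(n^{-3})$ at most $12$ are selected. Every common neighbour of $u$ and $v$ in $R$ lies in one of these at most $22$ selected cliques. A union bound over $u$ and $v$ gives~\ref{R:codeg}.

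\vspace{2mm}

Assume that~\ref{R:deg} and~\ref{R:codeg} hold, fix $j$ and let $F:=E_j\cup R$. Below, $\Lambda$ stands for a factor of the form $(\log n)^{O(1)}$, which may change from line to line. Consider a clique $Q_i\neq Q_j$ that shares an edge with $Q_j$, and let $s$ be the number of components of the graph $F[Q_i]$. Then $1\leq s\leq r-1$. By~\ref{R:deg}, once one vertex of each component is known, there are at most $\Lambda$ possibilities for $Q_i$. We bound the contribution to $w_j(I)$ in three cases.

First suppose that $E_i\subseteq F$. Then every vertex of $Q_i\setminus Q_j$ is a common neighbour in $R$ of two vertices of $Q_j$. By~\ref{R:codeg}, all such cliques $Q_i$ lie in one set of at most $r+22rh$ vertices. So they contribute at most $L-1$.

Next suppose that $s=1$ and $E_i\not\subseteq F$. There are at most $\Lambda$ such cliques, and they contribute at most $\Lambda q=o(1)$ by~\eqref{eq:basic}.

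Finally suppose that $2\leq s\leq r-1$. If $r=3$, then $Q_i$ consists of an edge of $Q_j$ and a vertex that is isolated in $F[Q_i]$. By~\ref{C:codeg} and~\ref{C:deg}, these triangles contribute at most
\[12p^{3/2}nq^2\leq\Lambda p^{-1/2}n^{-1/3}\leq\Lambda n^{-1/6}=o(1).\]
So let $r\geq4$. Choose a vertex $v\in Q_i\cap Q_j$ and one vertex from each component not containing $v$. The latter vertices form an $(s-1)$-clique in $N^\Gamma(v)$. By~\ref{C:count}, there are therefore at most $\Lambda n^{s-1}p^{\binom s2}$ possibilities for $Q_i$. A graph with $r$ vertices and $s$ components has at most $\binom{r-s+1}2$ edges, so
\[|E_i\setminus F|\geq\binom r2-\binom{r-s+1}2=\binom s2+(s-1)(r-s).\]
As $pq\leq\Lambda n^{-2/r}$, the contribution of these cliques is at most
\[\Lambda n^{s-1}(pq)^{\binom s2}q^{(s-1)(r-s)}\leq\Lambda\big(n^{1/r}q\big)^{(s-1)(r-s)}.\]
By~\ref{C:deg} we have $n^{1/r}q\leq\Lambda n^{1/(2r-3)-1/r}$, and this exponent is negative for $r\geq4$. So the contribution is $o(1)$.

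Altogether $w_j(I)\leq L-1+o(1)\leq L$ for every $j$, as required.
\end{proof}

\section{Concluding remarks}\label{sec:conclude}

Theorem~\ref{thm:main} determines the order of magnitude of the threshold, but not its leading constant. For $G=K_n$, the sharp threshold is known through the work of Kahn~\cite{Kahn}, Riordan~\cite{Riordan} and Heckel~\cite{Heckel}. Our proof loses a constant factor in each of Theorem~\ref{thm:FKNP}, Proposition~\ref{prop:spread} and Proposition~\ref{prop:coupling}. In an $(n,d,\lambda)$-graph with $\lambda=o(d^2/n)$, every vertex lies in $(1+o(1))d^3/(2n)$ triangles, which suggests the following.

\begin{qn}
Let $G$ be an $(n,d,\lambda)$-graph with $3\mid n$, $d>0$ and $\lambda=o(d^2/n)$. Is $(2n\log n)^{1/3}/d$ a sharp threshold for $G_q$ to contain a triangle factor?
\end{qn}

For $r\geq4$, we do not claim that the condition $\beta\leq\eps p^{r-1}n$ is necessary. As discussed in~\cite{Morris}, its tightness is tied to the problem of constructing dense $K_r$-free pseudorandom graphs. Theorem~\ref{thm:main} shows that this condition, which is the standard one for finding a single copy of $K_r$, already makes clique factors as robust as they are in a random graph of the same density.

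\end{document}
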